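# Identifying bandlimited pseudodifferential operators: measurable supports and the critical area

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kailath–Bello problem asks for which sets $S\subset\mathbb R^{2d}$ every operator with symbol bandlimited to $S$ can be stably recovered from its action on a single input. We prove that this is possible for every bounded measurable set of measure less than one, with constants independent of its shape, and impossible for every measurable set of measure greater than one. We then solve the critical case for planar convex sets: a convex set of area one is identifiable if and only if it is a centrally symmetric polygon. The same obstruction completes the classification of planar convex domains that have a Riesz basis of exponentials.

## 1. Introduction

Write $e(s)=e^{2\pi is}$ and $n=2d$. For $z=(t,\nu)\in\mathbb R^n$ and $\eta\in L^2(\mathbb R^n)$ put

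$$\rho(z)f(x)=e\big(\nu\cdot(x-t/2)\big)f(x-t),\qquad H_\eta=\int\eta(z)\rho(z)\,dz .$$

Up to a unimodular factor, the *spreading function* $\eta$ is the symplectic Fourier transform of the Kohn–Nirenberg symbol of $H_\eta$. The Hilbert–Schmidt norm of $H_\eta$ is $\|\eta\|_2$. If $\eta$ has compact support, then $H_\eta$ acts on $\mathcal S'(\mathbb R^d)$.

Motivated by the sampling theory of operators, Molahajloo and Pfander [MP] bounded pseudodifferential operators by modulation norms of their symbols. For $\eta$ supported in a fixed bounded set $S$, their main theorem gives
$$\|H_\eta g\|_2\le C_S\|g\|_{M^{\infty,\infty}}\|\eta\|_2.$$
The basic question of that sampling theory is when a single input $g$ reverses this inequality.

**Definition.** A measurable set $S\subset\mathbb R^n$ is *identifiable*, with bounds $0<A\le B<\infty$, if there is $g\in\mathcal S'(\mathbb R^d)$ such that

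$$A\|\eta\|_2\le\|H_\eta g\|_2\le B\|\eta\|_2\tag{1.1}$$

for all compactly supported $\eta\in L^2(S)$.

### Previous results

Kailath [K] and Bello [Be] predicted that the threshold is measure one. For $d=1$ the following is known; see the survey [WPK].

* A rectangle is identifiable exactly when its area is at most one (Kozek–Pfander [KP]).
* Compact sets of area less than one are identifiable, and open sets of area greater than one are not (Pfander–Walnut [PW1]; see also [P]).
* Pfander and Walnut [PW2] characterized the sets that can be identified by periodic delta trains. Their condition bounds the covering multiplicity of lattice translates of $S$. At area one it requires $S$ to multi-tile with a lattice.

These results leave two gaps. First, the sufficiency proofs give constants that depend on the shape of $S$, and they fail for general measurable sets. An open dense subset of a square of area two can have arbitrarily small measure, yet it violates the covering condition for every lattice. Second, the results do not decide the case of a disc, a triangle or a generic symmetric octagon of area one.

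### New results

**Theorem 1.**

1. Given $d$, $R$ and $\alpha<1$, there are $A,B>0$ such that every measurable set of measure at most $\alpha$ contained in a ball of radius $R$ in $\mathbb R^{2d}$ is identifiable with bounds $A,B$.
2. No measurable set of measure greater than one is identifiable.

A *convex domain* is a nonempty bounded open convex set.

**Theorem 2.** A convex domain of area one in $\mathbb R^2$ is identifiable if and only if it is a centrally symmetric polygon. In $\mathbb R^{2d}$, an identifiable convex domain of measure one is centrally symmetric, and its facets cover almost all of its boundary.

Thus the disc and the triangle of area one are not identifiable, while every symmetric polygon of area one is, with no arithmetic condition on its vertices. Theorems 1 and 2 decide the problem for all planar convex sets.

Ortega-Cerdà [O] and Wan [W] recently proved that balls and triangles have no Riesz basis of exponentials. Their results include convex domains with $C^2$ boundary [O] and polytopes having a facet parallel to no other facet [W]. Debernardi and Lev [DL] constructed such bases on all centrally symmetric convex polygons. Our proof of Theorem 2 closes the gap between these results in the plane.

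**Theorem 3.** A planar convex domain has a Riesz basis of exponentials if and only if it is a centrally symmetric polygon. In every dimension $n\ge2$, a convex domain with such a basis is centrally symmetric, and its facets cover almost all of its boundary.

We do not settle identifiability for general unbounded sets of measure less than one. At measure one, we do not classify nonconvex sets, or convex sets when $d\ge2$.

### Methods and credit

Section 3 combines the periodic method of [PW1] with the Marcus–Spielman–Srivastava theorem [MSS]. The latter was applied to exponential frames in [NOU], and its use for selecting one point from each pair follows [BL].

Sections 4 and 5 use invariant measures on translation hulls, as in [ER, O]. The spectral cutoffs come from [O]. Comparing nearby translates of $S$ comes from [KNO, W], and combining this with compactness comes from [W]. We add a change of variables that removes the Heisenberg twist, and a dimension inequality that compares opposite facets.

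Section 6 constructs nonperiodic delta trains from tilings of the line.

## 2. Conventions

Functions also denote the corresponding multiplication operators. Put

$$[z,z']=\nu\cdot t'-\nu'\cdot t,\qquad e_w(z)=e([z,w]),\qquad \tau_u\eta(z)=e([u,z]/2)\,\eta(z-u),$$

and write $\Phi_g\eta=H_\eta g$. Since $\rho(z)\rho(w)=e([z,w]/2)\rho(z+w)$,

$$\Phi_{\rho(w)g}=\rho(w)\Phi_g\,e_w,\qquad \Phi_g\tau_u=\rho(u)\Phi_g.\tag{2.1}$$

By (2.1) and the metaplectic representation, identifiability with given bounds is invariant under translations and linear symplectic maps of $S$.

## 3. Sets of measure less than one

We use two published theorems.

**[LPW].** For every prime $p$ there is $c\in\mathbb C^{\mathbb Z_p}$ such that all minors of the $p\times p^2$ matrix $G=\big(c_{x-k}\,e(\ell x/p)\big)_{x,(k,\ell)}$ are nonzero.

**[MSS, Theorem 1.4].** Let $v_1,\dots,v_m$ be independent, finitely supported random vectors in a finite-dimensional Hilbert space. If $\sum\mathbb E\,v_iv_i^*=I$ and $\mathbb E\|v_i\|^2\le\kappa$, then some outcome satisfies $\|\sum v_iv_i^*\|\le(1+\sqrt\kappa)^2$.

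If only $\sum\mathbb E\,v_iv_i^*\le I$, and $\kappa\le1$, we may add short deterministic vectors to obtain equality. Hence some outcome satisfies

$$\sum v_iv_i^*\le\sum\mathbb E\,v_iv_i^*+3\sqrt\kappa\,I.\tag{3.1}$$

Set $\varepsilon=(1-\alpha)/2$ and choose $\beta>0$ with $(4\beta)^d\le\varepsilon$. Choose an integer $K\ge1$ and a symplectic dilation $M_0$ that maps $\overline{B(0,R)}$ into the interior of

$$Q=[-\beta,\beta]^d\times[-K/2,K/2]^d.$$

Put $\mathcal I=\mathbb Z^d+[-2\beta,2\beta]^d$. Constants in this section may depend on $d,R,\alpha$, but not on $S$.

We construct two inputs. The first recovers $\eta$ outside a small exceptional set, without using the output on $\mathcal I$. The second handles the exceptional set and produces output only on $\mathcal I$.

**Lemma 3.1.** For every $\delta>0$ there are $c,C>0$ with the following property. If $S\subset B(0,R)$ and $|S|\le\alpha$, then there are a symplectic matrix $M$ with $MS\subset Q$, a partition $MS=S'\sqcup S''$ with $|S'|\le\delta$, and $g_0\in\mathcal S'$ such that

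$$c\|1_{S''}\eta\|\le\|1_{\mathcal I^c}\Phi_{g_0}\eta\|,\qquad\|\Phi_{g_0}\eta\|\le C\|\eta\|\qquad(\eta\in L^2(MS)).$$

*Proof.* **Choice of a lattice.** Choose $M$ at random, with a fixed smooth density on the symplectic group. Take the support compact and close enough to $M_0$ that $MB(0,R)\subset Q$. For a large odd prime $p$, choose $v$ independently and uniformly in $\{0,2,\dots,2p-2\}^n$, and set $u=v/p$. With probability $1-O(1/p)$,

$$[\lambda,v]\not\equiv0\pmod p\qquad\text{for all nonzero }\lambda\in\mathbb Z^n\cap(Q-Q).\tag{3.2}$$

The periodic function
$$F(z)=1_{\mathcal I}(t)+\sum_{\lambda\in\mathbb Z^n}1_{MS}(z+\lambda)$$
is uniformly bounded and has mean at most $1-\varepsilon$. Let

$$U=\Big\{z:\sum_{k=0}^{p-1}F(z+ku)>p\Big\}.$$

Averaging $F$ over the multiples of $u$ retains the Fourier modes $m$ with $m\cdot v\equiv0\pmod p$. This event has probability $1/p$ unless $m\in p\mathbb Z^n$. Chebyshev's inequality therefore gives

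$$\varepsilon^2\,\mathbb E\,|U\cap[0,1]^n|\le \frac Cp+\mathbb E\sum_{m\ne0}|\widehat F(pm)|^2 .$$

The contribution of $1_{\mathcal I}$ to the last sum tends to zero as $p\to\infty$.

The symplectic group is transitive on $\mathbb R^n\setminus\{0\}$, so each map $M\mapsto M^T\xi$ with $\xi\ne0$ is a submersion. By compactness and scaling, $M^T\xi$ has density at most $C|\xi|^{-n}$, supported in $C^{-1}|\xi|\le|\zeta|\le C|\xi|$. Thus

$$\mathbb E\sum_{m\ne0}|\widehat{1_S}(pM^Tm)|^2\le Cp^{-n}\int|\widehat{1_S}(\zeta)|^2\sum_{\substack{m\ne0\\|m|\asymp|\zeta|/p}}|m|^{-n}\,d\zeta\le C'p^{-n}.$$

We can therefore fix $p$, independently of $S$, so that some pair $M,v$ satisfies (3.2) and $|MS\cap U|\le\delta$. Put $S'=MS\cap U$.

**The input.** Let $\Delta=\sum_{k\in\mathbb Z^d}\delta_k$ and
$$g_0=\sum_{j=0}^{p-1}c_j\,\rho(ju)\Delta,$$
with $(c_j)$ from [LPW]. For $\lambda\in\mathbb Z^n$ we have $\rho(\lambda)\Delta=\pm\Delta$, and $\rho(v)\Delta=\Delta$.

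Let $D$ be a bounded fundamental domain of $L=\mathbb Z^n+\mathbb Zu$. By unitarity of the Zak transform,

$$(\zeta_x)_{x\in\mathbb Z_p}\longmapsto\sum_x\int_D\zeta_x(z)\,\rho(z)\rho(xu)\Delta\,dz$$

is unitary from $L^2(D;\mathbb C^p)$ onto $L^2(\mathbb R^d)$. In these coordinates, multiplication by $1_{\mathcal I^c}$ deletes those $x$ for which the time component of $z+xu$ lies in $\mathcal I$.

For $0\le k<p$ and $\lambda\in\mathbb Z^n$, the distribution $\rho(z+ku+\lambda)g_0$ is a unimodular multiple of

$$\sum_xc_{x-k}\,e(\ell x/p)\,\rho(z)\rho(xu)\Delta,\qquad\ell=[\lambda,v].$$

So $\Phi_{g_0}$ acts separately on each coset $z+L$, through columns of $G$. By (3.2), distinct points of $MS\cap(z+L)$ give distinct columns. If $z\notin U$, the number of these columns is at most the number of undeleted rows, so the resulting submatrix is injective. The set $U$ is $L$-periodic, and $G$ has only finitely many submatrices. Both estimates follow. ∎

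**Lemma 3.2.** There are $\delta,c,C>0$ such that for every measurable $S'\subset Q$ with $|S'|\le\delta$ there is $h\in\mathcal S'$ with the following properties: $\Phi_h$ maps $L^2(Q)$ into $L^2(\mathcal I)$ with norm at most $C$, and $\|\Phi_h\eta\|\ge c\|\eta\|$ for $\eta\in L^2(S')$.

*Proof.* Fix an integer $q$ with $K/q\le\beta/2$, and put

$$\Gamma_0=\big(\mathbb Z+\tfrac1q\{0,\dots,K-1\}\big)^d\times\mathbb Z^d,\qquad \Sigma_\Gamma(\eta)=\sum_{w\in\Gamma}\Big|\int\eta\,e_w\Big|^2 .$$

Parseval's identity and invertibility of the Vandermonde matrix $(e(jk/q))_{0\le j,k<K}$ give

$$c_0\|\eta\|^2\le\Sigma_{\Gamma_0}(\eta)\le\Sigma_{q^{-1}\mathbb Z^n}(\eta)=q^n\|\eta\|^2\qquad(\eta\in L^2(Q)).\tag{3.3}$$

**Halving.** Suppose some points of a set $\Gamma\subset\Gamma_0$ are grouped into disjoint pairs. We claim that some $\Gamma'\subset\Gamma$ contains exactly one point of each pair and satisfies

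$$\Sigma_{\Gamma'}(\eta)\ge\tfrac12\Sigma_\Gamma(\eta)-C\sqrt\delta\,\|\eta\|^2\qquad(\eta\in L^2(S')).\tag{3.4}$$

Let $x_w=q^{-n/2}e_{-w}1_{S'}$. Then $\sum x_wx_w^*\le I$ and $\|x_w\|^2\le\delta$. Give each unpaired point a dummy partner whose vector is zero. For each pair $\{w,w'\}$, choose uniformly among the four vectors $x_w\oplus\pm x_{w'}$ and $x_{w'}\oplus\pm x_w$.

Apply (3.1) and compress to each of the two summands. This splits $\Gamma$ into two parts, separating every pair, such that the quadratic form of each part is at most $\frac12\Sigma_\Gamma+C\sqrt\delta\|\cdot\|^2$. For infinite $\Gamma$, do this for finitely many pairs and take a diagonal limit. The upper bound for one part gives (3.4) for the other.

**Separation.** Divide $\mathbb R^n$ into half-open cubes of integer side $N$. After $\lceil\log_2((qN)^n)\rceil$ halvings within the cubes, each cube contains at most one point. Join points that lie in adjacent cubes. The edges of this graph split into at most $2\cdot3^n$ matchings, and we halve along each matching in turn. The result is an $N$-separated set $\Gamma\subset\Gamma_0$ with

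$$\Sigma_\Gamma(\eta)\ge(c_1N^{-n}-2C\sqrt\delta)\|\eta\|^2\qquad(\eta\in L^2(S')),\tag{3.5}$$

where $c_1$ and $C$ do not depend on $N$ or $\delta$.

**The input.** Choose $\varphi,\psi\in C_c^\infty(\mathbb R^d)$ with $\operatorname{supp}\varphi\subset[-\beta/2,\beta/2]^d$ and $|\langle\rho(z)\varphi,\psi\rangle|\ge\frac12$ on $Q$. A narrow approximate identity $\varphi$ and a plateau function $\psi$ will do. Put

$$h=\sum_{w\in\Gamma}\rho(w)\varphi,\qquad V_u(z)=\langle\rho(z)\rho(u)\varphi,\psi\rangle,\qquad m_u=\sup_Q|V_u|.$$

The numbers $m_u$ decay faster than any power of $|u|$. Since $h$ is supported in $\mathbb Z^d+[-\beta,\beta]^d$, every output $\Phi_h\eta$ with $\eta\in L^2(Q)$ is supported in $\mathcal I$. Moreover,

$$|\langle H_\eta\rho(w+u)\varphi,\rho(w)\psi\rangle|=\Big|\int\eta V_u\,e_w\Big|.\tag{3.6}$$

By (3.3) and (3.6), the numbers $\langle\Phi_h\eta,\rho(w)\psi\rangle$ have $\ell^2$ norm at most $C\|\eta\|$ on every coset of $q^{-1}\mathbb Z^n$. Integrating over the cosets and using Moyal's identity gives the upper bound.

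For $\eta\in L^2(S')$, separate the term $u=0$ from the others:

$$\Big(\sum_{w\in\Gamma}|\langle\Phi_h\eta,\rho(w)\psi\rangle|^2\Big)^{1/2}\ge\Sigma_\Gamma(\eta V_0)^{1/2}-q^{n/2}\|\eta\|\sum_{u\in q^{-1}\mathbb Z^n,\ |u|\ge N}m_u .$$

The last sum is $o(N^{-n/2})$. Fix $N$ large, and then fix $\delta$ so small that $2C\sqrt\delta\le c_1N^{-n}/2$. By (3.5), the right side is at least a positive constant times $\|\eta\|$. The system $\{\rho(w)\psi:w\in q^{-1}\mathbb Z^n\}$ is Bessel, so the lower bound follows. ∎

**Proof of Theorem 1(1).** Take $\delta$ from Lemma 3.2 and apply Lemma 3.1. By Section 2 we may replace $S$ by $MS$. Let $g=g_0+sh$, and write $\eta=\eta'+\eta''$ according to $S=S'\sqcup S''$. Restricting the output to $\mathcal I^c$ gives $\|\Phi_g\eta\|\ge c\|\eta''\|$. Also

$$\|\Phi_g\eta\|\ge(sc-C)\|\eta'\|-C(1+s)\|\eta''\|.$$

With $s=(C+1)/c$, these two inequalities give a uniform lower bound. The upper bound is $C(1+s)$. ∎

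## 4. Stationary inputs and the upper threshold

Let $S$ be a bounded set of positive measure that is identifiable with bounds $A,B$. Let $\Omega$ be the set of all $g$ satisfying (1.1).

By (2.1) and duality,
$$\int_{S+u}|\langle f,\rho(z)g\rangle|^2dz\le B^2\|f\|^2\qquad(f\in\mathcal S,\ u\in\mathbb R^n,\ g\in\Omega).$$
Integrate in $u$ over a large ball and dualize again. This gives

$$\|\Phi_g\eta\|\le C_r\|\eta\|\quad\text{whenever $\eta$ is supported in a ball of radius }r.\tag{4.1}$$

By (4.1) and the inversion formula for the short-time Fourier transform, $\Omega$ is bounded in $\mathcal S'$.

Suppose $g_k\in\Omega$ and $g_k\to g$ in $\mathcal S'$. For $\eta\in C_c^\infty$, the operator $H_\eta$ has a Schwartz kernel, so $\Phi_{g_k}\eta\to\Phi_g\eta$ in $L^2$. By (4.1), this convergence extends to all compactly supported $\eta\in L^2$. Thus $\Omega$ is closed, hence compact and metrizable, and $\Phi_g$ depends strongly continuously on $g$.

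From now on we identify inputs that differ by a unimodular constant. Then $w\cdot g=\rho(w)g$ is a continuous action of $\mathbb R^n$ on a compact metrizable space, so it has an invariant probability measure. Write $\mathbb E$ for the corresponding expectation.

**Proposition 4.1.** We have $|S|\le1$. If $|S|=1$, then almost surely $\Phi_g$ maps $L^2(S)$ onto $L^2(\mathbb R^d)$.

*Proof.* Let $U_g$ be the isometry in the polar decomposition of $\Phi_g|_{L^2(S)}$. By (2.1), $U_{\rho(w)g}=\rho(w)U_ge_w$. For a unit vector $\varphi\in L^2(\mathbb R^d)$, Moyal's identity, invariance and Plancherel's theorem give

$$\begin{aligned}|S|&=\mathbb E\int|\langle\rho(w)U_g1_S,\varphi\rangle|^2dw\\&=\mathbb E\int|\langle U_g(e_{-w}1_S),\varphi\rangle|^2dw=\mathbb E\|U_g^*\varphi\|^2\le1 .\end{aligned}$$

If $|S|=1$, then $\varphi$ lies in the range of $U_g$ almost surely. Apply this to each vector of an orthonormal basis. ∎

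Every measurable set of measure greater than one has a bounded subset of measure greater than one. This proves Theorem 1(2).

## 5. The obstruction at measure one

Let $S$ be an identifiable convex domain of measure one. Apart from the invariant measure, this section uses only the following properties.

* **(P1)** The local bound (4.1) holds.
* **(P2)** $\|\Phi_{w\cdot g}\eta\|=\|\Phi_g(e_w\eta)\|$ and $\|\Phi_g\tau_u\eta\|=\|\Phi_g\eta\|$.
* **(P3)** Almost surely, $\Phi_g$ maps $L^2(S)$ onto its target Hilbert space, with bounds $A,B$.

For compactly supported $\eta$, let $Y_g\eta$ be the unique element of $L^2(S)$ with $\Phi_gY_g\eta=\Phi_g\eta$. The family $Y$ is *covariant*, meaning that $Y_{w\cdot g}=e_{-w}Y_ge_w$. Below, $Y_g1_E$ denotes the image of the function $1_E$.

### 5.1 A dimension inequality

**Lemma 5.1.** If $E\subset(S+v)\setminus S$ and $S\setminus(S+v)=F\sqcup F'$, with all sets Borel, then

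$$|E|\le|F'|+(B/A)^2\,\mathbb E\|1_FY_g1_E\|_2^2 .$$

*Proof.* For a bounded covariant family $X_g:L^2(E_1)\to L^2(E_2)$, where $E_1,E_2$ are bounded sets, put $\mathcal N(X)=\mathbb E\|X_g1_{E_1}\|^2$. Plancherel's theorem and invariance give

$$\mathcal N(X)=\mathbb E\int|\langle X_g1_{E_1},e_w1_{E_2}\rangle|^2dw=\mathbb E\int|\langle X_g(e_{-w}1_{E_1}),1_{E_2}\rangle|^2dw=\mathcal N(X^*).$$

Consequently, multiplying $X$ on either side by a covariant contraction does not increase $\mathcal N$.

Let $\eta\in L^2(E)$. The function $\eta-1_{S\cap(S+v)}Y_g\eta$ is supported in $S+v$ and has norm at least $\|\eta\|$. Its image under $\Phi_g$ equals that of $1_{F\cup F'}Y_g\eta$. Therefore

$$A\|\eta\|\le B\|1_{F\cup F'}Y_g\eta\|.\tag{5.1}$$

Let $N_g$ be the projection onto the kernel of $1_{F'}Y_g:L^2(E)\to L^2(F')$. Let $V_g$ be the partial isometry in the polar decomposition of this operator. Both families are covariant, and

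$$|E|=\mathcal N(N)+\mathcal N(V),\qquad\mathcal N(V)=\mathcal N(V^*)\le|F'|.$$

By (5.1), $A^2\mathcal N(N)\le B^2\mathcal N(1_FYN)\le B^2\mathcal N(1_FY)$. ∎

### 5.2 A spectral formula

Fix a ball $\mathcal B$ centred at $0$ that contains a neighbourhood of $\overline S$.

**Lemma 5.2.** There are a finite measure space $(\Theta,\sigma)$, a measurable map $\theta:\Theta\to\mathbb R^n$, a vector $\xi\in L^2(\sigma)$ and a bounded operator $T_0$ on $L^2(\sigma)$ with the following properties. Write $P_F$ for multiplication by $1_F(\theta)$, and put

$$y(P)=(PT_0P+1-P)^{-1}PT_0\xi .$$

Then $PT_0P\ge A^2P$ for every $P=P_{S-x}$, $x\in\mathbb R^n$. For Borel sets $E,F\subset\mathcal B$,

$$\mathbb E\|1_FY_g1_E\|_2^2=\int_E\|P_{F-x}\,y(P_{S-x})\|^2dx.\tag{5.2}$$

*Proof.* Define $T_g$ on $L^2(\mathbb R^n)$ by

$$\langle T_g\eta,\zeta\rangle=\frac1{|\mathcal B|}\int\big\langle\Phi_g(1_{\mathcal B+u}\eta),\Phi_g(1_{3\mathcal B+u}\zeta)\big\rangle\,du .$$

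By (P1) and (P2), these operators are uniformly bounded, form a covariant family, and commute with every $\tau_u$. For $\eta,\zeta\in L^2(\mathcal B)$ the right side equals $\langle\Phi_g\eta,\Phi_g\zeta\rangle$. Hence $1_ST_g1_S\ge A^21_S$, and on $L^2(\mathcal B)$,

$$Y_g=(1_ST_g1_S+1-1_S)^{-1}1_ST_g.\tag{5.3}$$

Regard $T=(T_g)$ as one operator on $L^2(\mathbb R^n\times\Omega)$. Covariance says that $T$ commutes with the operators
$$W_wf(z,g)=e_w(z)f(z,w\cdot g).$$
By the spectral theorem, identify $L^2(\Omega)$ with a space $L^2(\Theta,\sigma)$ on which composition with the action of $w$ becomes multiplication by $e_{-w}(\theta)$. The constant function $1$ becomes a vector $\xi$ supported on $\{\theta=0\}$.

Change variables to $x=z-\theta$. Then $W_w$ becomes multiplication by $e_w(x)$, and $1_F(z)$ becomes $P_{F-x}$. The twisted translations become

$$\tau_uf(x)=e([u,x]/2)\,e([u,\theta]/2)\,f(x-u).$$

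Let $\mathcal D$ be multiplication by $e([x,\theta]/2)$. It follows that $\mathcal D^{-1}T\mathcal D$ commutes with all modulations and all ordinary translations in $x$. These act irreducibly on $L^2(\mathbb R^n)$, so
$$\mathcal D^{-1}T\mathcal D=I\otimes T_0$$
for a bounded operator $T_0$.

The operator $\mathcal D$ commutes with the cutoffs and fixes the vector $1_E(x)\xi$, which represents $1_E(z)$. Thus $P_{S-x}T_0P_{S-x}\ge A^2P_{S-x}$ for almost every $x$, and (5.3) gives (5.2).

For an arbitrary $x$, choose nonexceptional points $x_k\to x$. Since $S$ is open, $P_{S-x_k}f\to f$ for every $f$ in the range of $P_{S-x}$. So the lower bound holds at $x$ too. ∎

The lower bound passes to strong limits of the projections. The inverses in the definition of $y$ are uniformly bounded. Therefore, among projections satisfying the lower bound,

$$P_k\to P\text{ strongly}\quad\Longrightarrow\quad y(P_k)\to y(P).\tag{5.4}$$

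### 5.3 Facets and symmetry

Choose a vertical direction whose orthogonal complement has zero mass for the surface area measure of $S$. Almost every direction has this property. In the corresponding coordinates write

$$S=\{(t,s):t\in D,\ b(t)<s<a(t)\},$$

where $D\subset\mathbb R^{n-1}$ is open and convex, $a$ is concave and $b$ is convex. The two graphs cover almost all of $\partial S$. Put

$$x(t)=(t,a(t)),\qquad S^\flat=\{(t,s):t\in D,\ b(t)\le s<a(t)\},\qquad y^t=y(P_{S^\flat-x(t)}).$$

As $r\downarrow0$, the indicators of $S-x(t)-(0,r)$ converge pointwise to that of $S^\flat-x(t)$. By (5.4), the corresponding vectors $y$ converge to $y^t$.

For a Borel set $J\subset D$, let $\Gamma_J$ be the graph of $b$ over $J$. We claim that for every Borel set $I\subset D$,

$$|I|\le|D\setminus J|+(B/A)^2\int_I\|P_{\Gamma_J-x(t)}\,y^t\|^2dt.\tag{5.5}$$

By inner regularity we may assume that $I$ is compact. For small $\epsilon>0$, apply Lemma 5.1 with $v=(0,\epsilon)$ and
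$$E=\{x(t)+(0,r):t\in I,\ 0<r<\epsilon\}.$$
Take $F$ to be the part of $S\setminus(S+v)$ lying over $J$. Then $|E|=\epsilon|I|$ and $|F'|\le\epsilon|D\setminus J|$.

If $x(t)+(0,r)+\theta\in F$, then $x(t)+\theta$ lies within vertical distance $\epsilon$ of $\Gamma_J$. These vertical neighbourhoods decrease to $\Gamma_J$. Insert (5.2), divide by $\epsilon$, and let $\epsilon\downarrow0$. Dominated convergence gives (5.5).

For $\gamma\in\mathbb R^{n-1}$, let $I_\gamma$ be the largest open set on which $a$ is affine with gradient $\gamma$. Define $J_\gamma$ in the same way for $b$. Only countably many of these sets are nonempty.

Fix a vector $\theta=(\theta',\theta'')$. The condition $x(t)+\theta\in\Gamma_D$ says that the concave function
$$t\longmapsto a(t)+\theta''-b(t+\theta')$$
vanishes. A level set of a concave function is null unless it is the set of maxima, which is convex. On the interior of that set, $a$ and $b(\cdot+\theta')$ are affine with the same gradient. Hence, for almost every $t$,

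$$x(t)+\theta\in\Gamma_D\quad\Longrightarrow\quad t\in I_\gamma\text{ and }t+\theta'\in J_\gamma\text{ for some }\gamma.$$

Apply Fubini's theorem with the measure $\sigma$. The integrand in (5.5) vanishes for almost every $t\notin\bigcup I_\gamma$. For almost every $t\in I_\gamma$, it is unchanged when $J$ is replaced by $J\cap J_\gamma$.

Taking $I=D\setminus\bigcup I_\gamma$ and $J=D$ in (5.5) gives $\sum|I_\gamma|=|D|$. Taking $I=I_\gamma$ and $J=D\setminus J_\gamma$ gives $|I_\gamma|\le|J_\gamma|$. Since $\sum|J_\gamma|\le|D|$, equality holds for every $\gamma$.

So the facets cover almost all of $\partial S$, and opposite facets have equal area. The surface area measure of $S$ is therefore even. By Minkowski's uniqueness theorem, this measure determines a convex body up to translation. Hence $S$ is centrally symmetric.

### 5.4 Finitely many sides

Let $n=2$, and suppose that infinitely many $I_\gamma$ are nonempty. For each of them, (5.5) with $I=I_\gamma$ and $J=D$ gives a point $t_\gamma\in I_\gamma$ such that

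$$\|P_{\Delta_\gamma}y^{t_\gamma}\|\ge\frac A{2B},\qquad\Delta_\gamma=\Gamma_{J_\gamma}-x(t_\gamma).\tag{5.6}$$

The sets $\Delta_\gamma$ are open segments with distinct slopes in the boundary of the convex set $\overline S-\overline S$. They are therefore pairwise disjoint, and $P_{\Delta_\gamma}\to0$ strongly along every sequence of distinct slopes. To contradict (5.6), it suffices to find such a sequence along which $y^{t_\gamma}$ converges.

Pass to a sequence $x_k=x(t_{\gamma_k})$ with $x_k\to x$ and $(x_k-x)/|x_k-x|\to u$. We show that a subsequence of the functions $q\mapsto1_{S^\flat}(q+x_k-x)$ converges everywhere. Convergence is clear for $q\notin\partial S$. For $q\in\partial S$ there are three cases.

* If $q+ru\in S$ for some $r>0$, convexity gives $q+x_k-x\in S$ for large $k$.
* If $q-ru\in S$ for some $r>0$, convexity gives $q+x_k-x\notin\overline S$ for large $k$.
* Otherwise $q$ lies on one of the two supporting lines parallel to $u$. On each of these lines our functions are indicators of intervals, so a subsequence converges pointwise on both lines.

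Along this subsequence $P_{S^\flat-x_k}$ converges strongly. By (5.4), $y^{t_{\gamma_k}}$ converges, which is the desired contradiction. Thus $S$ is a polygon. This proves the necessity statements in Theorem 2.

### 5.5 Proof of Theorem 3

Suppose $\Lambda\subset\mathbb R^n$ is the frequency set of a Riesz basis of $L^2(S)$. Then $\Lambda$ is separated. The set $\Omega$ of weak limits of its translates is compact and metrizable, and every element of $\Omega$ gives a Riesz basis with the same bounds; see [O, §3] and [ER]. Choose a translation-invariant probability measure on $\Omega$.

Now let $e_w(z)=e(z\cdot w)$, let $\tau_u$ be ordinary translation, and put
$$\Phi_{\Lambda'}\eta=\Big(\int\eta\,e_\lambda\Big)_{\lambda\in\Lambda'}\in\ell^2(\Lambda')\qquad(\Lambda'\in\Omega).$$
Properties (P1)–(P3) hold. Sections 5.1–5.4 apply in any dimension, with $\mathcal D=I$, and they do not otherwise use the value of $|S|$. This proves necessity. Sufficiency in the plane is the theorem of Debernardi and Lev [DL]. ∎

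## 6. Symmetric polygons of area one are identifiable

We cut the polygon into layers and assign a delta train to each layer. The trains are positioned so that their outputs fill the line exactly. Two lemmas are needed.

### 6.1 Elimination

**Lemma 6.1.** Let $\Phi_1,\dots,\Phi_J:\mathcal X\to\mathcal Y$ be bounded operators between Hilbert spaces. Let

$$\mathcal X=\mathcal X_0\supset\dots\supset\mathcal X_J=0,\qquad0=\mathcal Y_0\subset\dots\subset\mathcal Y_J\subset\mathcal Y$$

be closed subspaces. Suppose that $\Phi_j\mathcal X_{j-1}\subset\mathcal Y_j$ and that, for some $c>0$,

$$\operatorname{dist}(\Phi_jf,\mathcal Y_{j-1})\ge c\operatorname{dist}(f,\mathcal X_j)\qquad(f\in\mathcal X_{j-1}).$$

Then some linear combination of the $\Phi_j$ is bounded below.

*Proof.* By downward induction we find a combination $\Psi_j$ and $c_j>0$ such that $\operatorname{dist}(\Psi_jf,\mathcal Y_j)\ge c_j\|f\|$ on $\mathcal X_j$. Start with $\Psi_J=0$.

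Write $f\in\mathcal X_{j-1}$ as $f'+f''$, where $f''\in\mathcal X_j$ and $f'\perp\mathcal X_j$. The distance from $(s\Phi_j+\Psi_j)f$ to $\mathcal Y_{j-1}$ is at least each of

$$sc\|f'\|-\|\Psi_j\|\,\|f\|\qquad\text{and}\qquad c_j\|f''\|-\|\Psi_j\|\,\|f'\|.$$

For large $s$, the maximum of these is at least a positive multiple of $\|f\|$. Set $\Psi_{j-1}=s\Phi_j+\Psi_j$. ∎

### 6.2 Tilings and sine-type functions

Let $PW[\alpha,\beta]$ be the space of $L^2(\mathbb R)$ functions with spectrum in $[\alpha,\beta]$. It is zero if $\beta\le\alpha$.

Call a separated set $Z\subset\mathbb R$ a *sine set of density $h$* if it is the zero set of an entire function $F$ of exponential type, with simple zeros, such that

$$|e^{-\pi ihz}F(z)|\asymp e^{\pi h|\operatorname{Im}z|}\qquad(|\operatorname{Im}z|\ge1).$$

We use the following classical facts about sine-type functions; see [L, Lectures 22–23].

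* **(S1)** On the real line, $F$ is bounded. It is bounded away from zero on sets at positive distance from $Z$.
* **(S2)** Restriction to $Z$ is an isomorphism $PW[\alpha,\alpha+h]\to\ell^2(Z)$, with bounds independent of $\alpha$. This is the Levin–Golovin theorem.
* **(S3)** Multiplication by $F$ is an isomorphism from $PW[\alpha,\beta-h]$ onto $\{f\in PW[\alpha,\beta]:f|_Z=0\}$. The bounds are uniform for $\alpha,\beta$ in a bounded set.

Fact (S3) follows from the Paley–Wiener theorem by comparing norms on the line $\operatorname{Im}z=1$.

**Lemma 6.2.** Let $\ell_i,h_i>0$ for $0\le i\le r$, with $\sum\ell_ih_i=1$. Then $\mathbb R$ can be tiled by intervals of types $0,\dots,r$ so that type $i$ has length $\ell_i$ and its left endpoints form a sine set of density $h_i$.

*Proof.* The case $r=0$ is trivial. Put $\varrho_i=\ell_ih_i$, take $L$ large, and let $x_m=\sum_i\ell_i\lfloor mLh_i\rfloor$ for $m\ge0$. Fill $[x_m,x_{m+1}]$ with
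$$\lfloor(m+1)Lh_i\rfloor-\lfloor mLh_i\rfloor$$
intervals of each type $i$. Intervals of the same type are consecutive, and the order of the types is chosen below.

Let $\chi_i$ be the indicator of the union of the intervals of type $i$. Define $E_i$ by $E_i''=\chi_i-\varrho_i$ and $E_i(0)=E_i'(0)=0$. Then $\sum E_i=0$ and $E_i'(x_m)=O(1)$. Integration gives

$$E_i(x_{m+1})-E_i(x_m)=\frac{L^2}2\varrho_i\Big(\sum_{l\text{ after }i}\varrho_l-\sum_{l\text{ before }i}\varrho_l\Big)+O(L),$$

with constants independent of $m$ and $L$.

Order the types by increasing $q_i=E_i(x_m)/\varrho_i$. The increment of $\sum E_i^2/\varrho_i$ is then

$$-L^2\sum_{i<l}\varrho_i\varrho_l|q_i-q_l|+O(L|q|)+O(L^4).$$

Since $\sum\varrho_iq_i=0$, this is at most $-cL^2|q|+CL^4$ once $L$ is large. Hence the values $E_i(x_m)$ stay bounded. It follows that $E_i$ and $E_i'$ are bounded on $[0,\infty)$. Reflect the tiling to cover the negative half-line.

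Replace each interval of type $i$ by a point mass $\ell_i$ at its midpoint. This preserves its mass and first moment, so it changes $E_i$ and $E_i'$ only by bounded functions. After a translation, we conclude that the counting measure of the set $Z$ of left endpoints of type $i$ has the form
$$h_i\,dy+E'',\qquad E\text{ and }E'\text{ bounded}.$$

In particular, the points of $Z$ are $k/h_i+O(1)$, $k\in\mathbb Z$. So
$$\Pi(z)=\lim_{R\to\infty}\prod_{y\in Z,\ |y|<R}\frac{y-z}{y-\mathrm i}$$
is entire of exponential type, by Lindelöf's theorem. Put $k_z(y)=\log|y-z|-\log|y-\mathrm i|$. Two integrations by parts give

$$\log|\Pi(z)|=\pi h_i(|\operatorname{Im}z|-1)+\int E\,k_z''\,dy .$$

For $|\operatorname{Im}z|\ge1$ we have $\int|k_z''|\le2\pi$. Thus $F(z)=e(h_iz/2)\Pi(z)$ has the required properties. ∎

### 6.3 The construction

Let $S$ be a centrally symmetric convex polygon of area one. After a translation and a rotation, it is centred at $0$ and has two vertical sides:

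$$S=\{(t,\nu):|t|<t_*,\ b(t)<\nu<a(t)\},\qquad b(t)=-a(-t).$$

Identify $\eta\in L^2(S)$ isometrically with the family $f=(f_t)$, where

$$f_t(y)=\int\eta(t,\nu)\,e(\nu t/2)\,e(\nu y)\,d\nu\in PW[b(t),a(t)].$$

If $g=\sum c_y\delta_y$ has bounded weights and separated support, then

$$\Phi_g\eta(x)=\sum_yc_y\,f_{x-y}(y).\tag{6.1}$$

The Plancherel–Pólya inequality shows that $\Phi_g$ is bounded on $L^2(S)$. It remains to choose $g$ so that $\Phi_g$ is bounded below.

**Step 1: layers.** The width $W=a-b$ is even, concave and piecewise linear. Let $0<W_0<\dots<W_r$ be its values at the abscissae of the vertices.

On $\{t<0:W_{i-1}<W(t)<W_i\}$, the functions $a$ and $b$ have constant slopes $s_i^+>s_i^-$, respectively. On the mirror interval, $a$ has slope $s_i^-$ and $b$ has slope $s_i^+$.

Choose an integer $k\ge2$ so large that the numbers

$$h_i=\frac{W_i-W_{i-1}}k\quad(1\le i\le r),\qquad h_0=W_0-2\sum_{i\ge1}h_i$$

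are all positive. Cut $[0,W_r]$ at heights $0=H_0<\dots<H_J=W_r$ as follows.

* Cut $[0,W_0]$ into one layer of thickness $h_0$ and two layers of thickness $h_i$ for each $i\ge1$. Call these layers *flat*.
* Cut each $[W_{i-1},W_i]$ into $k$ layers of thickness $h_i$. Call these layers *sloped*.

In both cases $i$ is the *type* of the layer, written $i(j)$ for layer $j$. The *base* of layer $j$ is $(-t_j,t_j)=\{W>H_{j-1}\}$.

For a flat layer, $t_j=t_*$ and $W\ge H_j$ on the whole base. For a sloped layer of type $i$, we have $W\ge H_j$ except on two *tips*, one at each end of the base. Each tip has length $\omega_i=h_i/(s_i^+-s_i^-)$.

**Step 2: blocks.** A block of type $0$ is one copy of the flat base of type $0$. Its length is $\ell_0=2t_*$.

For $i\ge1$, let $j_1,\dots,j_k$ be the sloped layers of type $i$. Form a block of type $i$ by placing copies of the bases from left to right in the order

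$$\text{first flat layer},\quad j_1,\ j_2,\ \dots,\ j_k,\ j_1,\quad\text{second flat layer}.$$

Consecutive sloped bases overlap exactly in one tip. The first copy of $j_1$ is centred at the right end of the first flat base. The second copy is centred at the left end of the second flat base. Call the two halves of these copies that lie over the flat bases *hidden*.

Disregarding the hidden halves, almost every point of a block lies either in exactly one base and outside its tips, or in exactly two tips, belonging to different layers. The block has length

$$\ell_i=4t_*+\sum_{m=1}^k(2t_{j_m}-\omega_i).$$

Integrating $W$ layer by layer gives $\sum\ell_ih_i=|S|=1$. Tile the line by these blocks using Lemma 6.2. Let $Z_i$ be the set of left endpoints of the blocks of type $i$, and let $F_i$ be its entire function. The tiling identifies

$$L^2(\mathbb R)=\bigoplus_iL^2\big((0,\ell_i);\ell^2(Z_i)\big).\tag{6.2}$$

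Let $p_j^\pm$ be the centre, measured from the left end of the block, of the copy of base $j$ whose half $\pm t>0$ is not hidden. Thus $p_j^+=p_j^-$ except for the repeated layers. The union of the sets $Z_{i(j)}+p_j^\pm$ is separated, and the sets belonging to different layers are disjoint.

**Step 3: the subspaces $\mathcal X_j$.** Below, $\pm$ is the sign of $t$. Let $\mathcal X_j$ consist of those $f$ such that, for almost every $t$, the function $f_t$ vanishes on $Z_{i(l)}+p_l^\pm$ for all $l\le j$.

By repeated use of (S3), $f\in\mathcal X_{j-1}$ exactly when

$$f_t=G_j^\pm\tilde f_t,\qquad G_j^\pm(y)=\prod_{l<j}F_{i(l)}(y-p_l^\pm),\qquad\tilde f_t\in PW[b(t),a(t)-H_{j-1}].$$

Moreover $\|f_t\|\asymp\|\tilde f_t\|$, uniformly in $t$. In particular, such an $f_t$ is zero outside the base of layer $j$. For the same reason, $\mathcal X_J=0$.

Define

$$g_j=\sum_{p\in\{p_j^+,p_j^-\}}\ \sum_{y\in Z_{i(j)}}c_{j,p}(y)\,\delta_{y+p}.$$

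The weights are chosen in Step 4; their moduli will be bounded above and below.

Let $f\in\mathcal X_{j-1}$, $|t|<t_j$ and $p=p_j^\pm$. By (6.1), in the coordinates (6.2), $f_t$ contributes to $\Phi_{g_j}f$ at position $p+t$ the vector

$$R_{j,t}\tilde f_t=\big(c_{j,p}(y)\,G_j^\pm(y+p)\,\tilde f_t(y+p)\big)_{y\in Z_{i(j)}}.$$

All other output comes from hidden halves and lies over flat bases. By (S1), the factors multiplying $\tilde f_t(y+p)$ are bounded above and below.

If $t$ is outside the tips, the spectral interval of $\tilde f_t$ has length at least $h_{i(j)}$. By (S2), $R_{j,t}$ is then onto, with a uniformly bounded right inverse. Its kernel corresponds exactly to the fibre of $\mathcal X_j$ at $t$.

**Step 4: matching the tips.** Consider an overlap in a block of type $i$. It is the right tip of a base $j$, with centre $p=p_j^+$, and the left tip of a base $l$, with centre $p'=p_l^-$.

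The point at distance $u\in(0,\omega_i)$ from the left end of the overlap corresponds to $t=t_j-\omega_i+u$ and $t'=-t_l+u$. Put $\beta=b(t_j-\omega_i)$ and $\beta'=b(-t_l)$. The two spectral intervals are

$$\begin{aligned}[b(t),\,a(t)-H_{j-1}]&=\beta+[s_i^+u,\ h_i+s_i^-u],\\ [b(t'),\,a(t')-H_{l-1}]&=\beta'+[s_i^-u,\ s_i^+u].\end{aligned}$$

After removing the offsets $\beta$ and $\beta'$, which do not depend on $u$, these intervals partition one interval of length exactly $h_i$.

We therefore require, at every overlap,

$$c_{j,p}(y)\,G_j^+(y+p)\,e(\beta y)=c_{l,p'}(y)\,G_l^-(y+p')\,e(\beta'y)\qquad(y\in Z_i).$$

Give weight $1$ to the flat layers and to the first sloped copy in each block. Then solve these equations from left to right. By (S1), all the weights have moduli bounded above and below.

Fact (S2), together with orthogonality of the two spectral intervals, now gives

$$\|R_{j,t}\phi+R_{l,t'}\phi'\|^2\asymp\|\phi\|^2+\|\phi'\|^2,\tag{6.3}$$

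uniformly in $u$.

**Step 5: conclusion.** In the coordinates (6.2), let $\mathcal Y_j$ consist of the functions whose value at almost every position lies in the sum of the ranges of those maps $R_{l,t}$, $l\le j$, that are placed at that position. These sums of ranges are closed, by Step 3 and (6.3). Hence $\mathcal Y_j$ is closed.

The flat layers come first. So for a sloped layer $j$, the space $\mathcal Y_{j-1}$ already contains every function supported over the flat bases, including all hidden output. Thus $\Phi_{g_j}\mathcal X_{j-1}\subset\mathcal Y_j$ for every $j$.

Outside the tips of layer $j$, no other layer occupies the same position, and we use the bounded right inverse from Step 3. On the tips we use (6.3). Integrating in $t$ gives

$$\operatorname{dist}(\Phi_{g_j}f,\mathcal Y_{j-1})\ge c\operatorname{dist}(f,\mathcal X_j)\qquad(f\in\mathcal X_{j-1}).$$

By Lemma 6.1, some linear combination $g$ of the $g_j$ makes $\Phi_g$ bounded below on $L^2(S)$. This $g$ is a delta train with bounded weights and separated support, so it satisfies (1.1). The proof of Theorem 2 is complete. ∎
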